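# The Bow Construction of All Instantons on ALF Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every finite action unitary instanton on an ALF gravitational instanton, of cyclic or of dihedral type, comes from a unique solution of Nahm's equations on a bow. Nothing is assumed about the holonomy at infinity or the rate of curvature decay. We also show that this correspondence is a hyperkähler isometry of moduli spaces.

## 1. Introduction

By an *instanton* on a complete hyperkähler 4-manifold $X$ we mean a hermitian vector bundle $E$ with a unitary connection whose curvature $F_E$ is anti-self-dual and square integrable. The ADHM construction [ADHM78] produces every instanton on $\mathbb R^4$. Kronheimer and Nakajima [KN90] extended it to all ALE spaces and showed that it is an isometry of moduli spaces. The next class of spaces consists of the *ALF gravitational instantons*, whose volume grows cubically and whose curvature decays faster than quadratically. They come in two families. The cyclic family consists of $\mathbb R^3\times S^1$ and the multi-Taub-NUT spaces $TN_k$. The dihedral family $D_k$, $k\geq0$, begins with the Atiyah–Hitchin manifold [AH88].

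Cherkis [Che11] proposed that instantons on ALF spaces are classified by solutions of Nahm's equations on *bows*. Cherkis, Larraín-Hubach and Stern [CLS1, CLS2, CLS3] proved this on $TN_k$, together with the isometry, under the hypothesis of *maximal symmetry breaking*: the holonomy around the circles at infinity has distinct limiting eigenvalues. Algebro-geometric treatments of the generic case appear in [CH07, CH20]. The hypothesis excludes, for example, every nonabelian instanton with trivial holonomy.

Much less is known without it. Cherkis and Stern [CS25] showed that every instanton on $TN_k$ has quadratic curvature decay and splits asymptotically into $U(1)$ instantons. Their motivation was the question whether the Nahm transform sees the entire moduli space. For monopoles on $\mathbb R^3$ with arbitrary symmetry breaking, Charbonneau and Nagy [CN22] constructed solutions from Nahm data with reducible poles, and Mendizabal [Me24] constructed the hyperkähler metrics conjectured in [MS03]. On the dihedral spaces we know of no completeness theorem, even for generic holonomy.

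In this paper we prove completeness and isometry *for both families and for arbitrary holonomy*.

To state the results we first describe the spaces. Fix $l>0$. The *cyclic bow* is the circle $\mathbb R/l\mathbb Z$ and the *dihedral bow* is the interval $[0,l/2]$. Each is cut at $k\geq0$ interior points $p\neq0$, and each cut carries a vector $\nu_p\in\mathbb R^3$. For $p\neq p'$ we require $\nu_p\neq\nu_{p'}$, and in the dihedral case also $\nu_p\neq-\nu_{p'}$. A *bow solution* solves Nahm's equations, with matching conditions at the cuts and at finitely many marked points. Its discrete data form a *representation*. The precise definitions are in Section 2.

Each bow has a *small* representation, whose moduli space $X$ is a connected hyperkähler 4-manifold. In the cyclic case $X=TN_k$ (see [CLS2]), with metric
$$h\,d\mathbf x^2+h^{-1}(d\theta+\omega)^2,\qquad h=l+\sum_p\frac1{2|\mathbf x-\nu_p|},\qquad d\omega=*dh.\tag{1.1}$$
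In the dihedral case $X$ is the $D_k$ space of Cherkis and Kapustin [CK98, CHi05]. By theorems of Minerbe [Min11] and Chen–Chen [CC19], every ALF gravitational instanton belongs to one of these two families. We use that classification only to know that no space has been left out.

Outside a compact set, $X$ is fibred by circles, and the eigenvalues of the holonomy of an instanton $E$ around them converge at infinity (Corollary 4.4). In the cyclic case, call a point $s$ of the bow *resonant* for $E$ if $e^{-2\pi is/l}$ is a limiting eigenvalue. In the dihedral case, call it resonant if one of $e^{\pm2\pi is/l}$ is. A bow solution is *regular* if no small solution is a direct summand of it. The *Up transform* assigns to a regular solution $\mathcal B$ a bundle with connection $\mathrm{Up}(\mathcal B)$ on $X$, built from the cokernel of a family of ordinary differential operators.

**Theorem 1.2.** *Let $X$ be of cyclic or dihedral type.*

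1. *For every regular bow solution $\mathcal B$, $\mathrm{Up}(\mathcal B)$ is an instanton with quadratic curvature decay.*
2. *Every isomorphism $\mathrm{Up}(\mathcal B)\cong\mathrm{Up}(\mathcal B')$ is induced by a unique isomorphism $\mathcal B\cong\mathcal B'$.*
3. *An instanton is isomorphic to some $\mathrm{Up}(\mathcal B)$ if and only if no cut is resonant for it.*

*The space $X$ and its circle fibration do not depend on the positions of the cuts. Hence every instanton on $X$ is obtained from a bow solution.*

**Theorem 1.3.** *Fix a representation, and let $\mathcal M$ be the space of its regular solutions modulo gauge. Then $\mathcal M$ is a hyperkähler manifold with an isometric action of a compact group $K$ of changes of framing. The Up transform identifies $\mathcal M/K$ with the set of isomorphism classes of instantons having this representation. Its differential at $\mathcal B$ is a quaternion linear isomorphism of $T_{\mathcal B}\mathcal M$ onto*
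$$\mathcal H_E=\{a\in L^2(X,T^*X\otimes\mathfrak u(E)):\ d_\nabla^*a=0,\ d_\nabla^+a=0\},\qquad E=\mathrm{Up}(\mathcal B),$$
*and it multiplies norms by $2\pi$.*

**Remark 1.4.** The rank of $E$ and the dimension of $\mathcal H_E$ are given by the index formula (2.9), although the deformation operator on $X$ is not Fredholm. The representation itself is read off from Dirac operators on $X$; we do not give a topological formula for it. Theorem 1.2 also recovers the curvature decay of [CS25] and extends it to the dihedral spaces.

**Remark 1.5.** Our dihedral bow is the chain of [CK98], with a pole at each end, rather than the affine Dynkin bow of [Che11]. This is what allows all $k\geq0$. The conditions at the marked points are of the kind studied by Gaiotto and Witten [GW09] and, for monopoles, in [CN22].

The algebra in our proof descends from Corrigan and Goddard [CG84], through [BvB89, KN90, CLS3]. The difficulty is analytic. One twists $E$ by tautological bundles $R_s$ and recovers the bow solution from the twisted Dirac operators. At resonant $s$ these are not Fredholm. In [CLS3] they are handled with asymptotic expansions, which require more than is available in general.

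We use a concavity property in place of expansions. Let $G_s$ be the Green's operator of the Laplacian on $E\otimes R_s$. A certain second order operator in $s$, applied to $G_s$, is nonnegative. This remains true when a mass is added to the Laplacian, and the massive Green's operator has no singularity in $s$. It follows that $G_s$ is semiconcave across the resonances. All the matching conditions follow from this fact, and the corner of $G_s$ produces the fundamental data.

In the other direction we compute $G_s$ explicitly from the bow solution, which gives uniqueness. The only asymptotic analysis needed concerns the small solutions, and it is carried out in Section 4.

## 2. Bow Solutions

Let $\sigma_j$ be the Pauli matrices. Let $V$ be a hermitian bundle over an interval, with unitary connection $\nabla_s$. Nahm's equations for hermitian endomorphisms $T_1,T_2,T_3$ are
$$\nabla_sT_3=i[T_1,T_2]\quad\text{and cyclic permutations.}\tag{2.1}$$
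They determine their own boundary behavior.

**Lemma 2.2.** *Let $T$ solve (2.1) on $(0,s_0]$. In a parallel frame,*
$$T=\rho/s+T^0+O(s^{1/2}),$$
*where $\rho$ is a representation of $\mathfrak{su}(2)$ and $T^0$ commutes with $\rho$. Every $L^2$ solution of $h'=(\sigma\cdot T)h$ has a $\rho$-invariant limit at $0$ and satisfies $\sup|h|\leq C\|h\|_{L^2}$. The constant depends only on $\rho$, $s_0$ and $\sup|T-\rho/s|$.*

*Proof.* Differentiating (2.1) gives $\frac12(|T|^2)''\geq\sum|[T_i,T_j]|^2$. The characteristic polynomials of $T_1+iT_2$ and $T_2+iT_3$ are constant. A commuting hermitian triple for which both matrices are nilpotent is zero. So, by compactness, the right side is at least $c|T|^4-C$. The usual barrier argument gives $|T|\leq C/s$.

As in [Kro90], in the variable $-\log s$ the triple $sT$ follows the gradient flow of a cubic polynomial, whose critical points are the representations. Being bounded, it converges to some $\rho$, by Łojasiewicz's theorem. The remainder $S=T-\rho/s$ satisfies $sS'=LS+O(s|S|^2)$. On the spin $j$ part of $\mathrm{End}\,V$, the eigenvalues of $L$ are among $j,-1,-j-1$, and the eigenspace for $-1$ is tangent to the conjugacy class of $\rho$. The critical set is therefore Morse–Bott, and $S=O(s^{\epsilon-1})$ for some $\epsilon>0$. No eigenvalue lies in $(-1,0)$, so variation of constants doubles $\epsilon$ until $S$ is bounded. One more application gives the expansion.

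The eigenvalues of $\sigma\cdot\rho$ are $j\geq0$ and $-j-1\leq-\frac32$. The last assertion follows by variation of constants, with the $L^2$ forcing term $(\sigma\cdot S)h$. ∎

A *representation* of the bow consists of the following data.

- A finite set $\Lambda$ of marked points, disjoint from the cuts. In the dihedral case it contains both ends of the bow. We put $M_\lambda=\mathbb C$ at an interior point, and $M_\lambda=\mathbb C^2$, with spin $\frac12$, at an end.
- A hermitian bundle $V$ on each closed subinterval between consecutive cuts or marked points. The fibres $V_{\lambda\pm}$ adjacent to $\lambda\in\Lambda$ carry representations $\rho_\pm$ of $\mathfrak{su}(2)$. At an end only one sign occurs.
- For each $\lambda$, hermitian spaces $V_\lambda$ and $W_\lambda$, and equivariant isometric embeddings $\iota_\pm:M_\lambda\otimes V_\lambda\to V_{\lambda\pm}$.

A *doublet* is a pair of operators $\Xi=(\Xi_1,\Xi_2)$. Its conjugate is $\tilde\Xi=(\Xi_2^*,-\Xi_1^*)$, so that conjugating twice changes the sign. We write $(\Xi^*\Xi)_0$ for the traceless part of the $2\times2$ matrix $(\Xi_A^*\Xi_C)$.

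A *bow solution* $\mathcal B$ consists of a solution of (2.1) on each subinterval, with residue $\rho_\pm$ at $\lambda\pm$ and no pole at the cuts, together with doublets $B:V_{p-}\to V_{p+}$ and $Q:V_\lambda\to W_\lambda$, such that
$$\sigma\cdot(T(p-)-\nu_p)=-(B^*B)_0,\qquad \sigma\cdot(T(p+)-\nu_p)=(\tilde B^*\tilde B)_0,\tag{2.3}$$
$$\sum_\pm\pm\operatorname{tr}_{M_\lambda}\big(\iota_\pm^*\,(\sigma\cdot T^0_\pm)\,\iota_\pm\big)=(Q^*Q)_0.\tag{2.4}$$
Isomorphisms are unitary maps intertwining all the data. An interior marked point with $W_\lambda=0$ and both $\iota_\pm$ onto may be added or erased freely. All formulas are covariant under $SU(2)$, acting on the doublet index and rotating $T$ and $\nu$.

The two rows of the matrix $\nabla_s+\sigma\cdot T$ are the doublet $N=(\nabla_s+T_3,\,T_1-iT_2)$ and its conjugate. We call $N,\tilde N,B,\tilde B,Q,\tilde Q$ the *rows* of $\mathcal B$.

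Given two solutions, let $\mathcal U(\mathcal B,\mathcal B')$ be the space of piecewise $H^1$ sections $u$ of $\mathrm{Hom}(V,V')$ such that
$$u(\lambda\pm)=\iota'_\pm(1\otimes u_\lambda)\iota_\pm^*\quad\text{for some }u_\lambda:V_\lambda\to V'_\lambda.\tag{2.5}$$
We let $u$ act as zero on the spaces $W_\lambda$. Define
$$\mathcal D_Au=(\Xi'_Au-u\,\Xi_A)_{\text{rows }\Xi}\in H(\mathcal B,\mathcal B'),\qquad A=1,2.$$
The Hilbert space $H$ has an $L^2$ component for each of $N,\tilde N$, and a finite dimensional component for every other row. Hardy's inequality and the equivariance of $u(\lambda\pm)$ show that $\mathcal D_A$ is bounded. We have
$$\mathcal D_A(uw)=(\mathcal D_Au)w+u\,\mathcal D_Aw.\tag{2.6}$$

Write $h^1,h^2$ for the components of $h\in H$ along $N,\tilde N$. Away from $\Lambda$, the adjoint $\mathcal D_A^*:H\to\mathcal U^*$ is $\sum_\Xi(\Xi_A'^*h_\Xi-h_\Xi\Xi_A^*)$, plus the boundary term $\pm h^A$ at $p\mp$. Let $\mathcal D=(\mathcal D_1,\mathcal D_2):\mathcal U\oplus\mathcal U\to H$.

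**Lemma 2.7.** *We have $\mathcal D_A^*\mathcal D_C=\delta_{AC}\,q$, where*
$$q(u)=\int\Big(|\nabla_su|^2+\sum_j|T_j'u-uT_j|^2\Big)ds+\frac12\sum_{A}\sum_{\Xi\neq N,\tilde N}|\Xi_A'u-u\,\Xi_A|^2.\tag{2.8}$$
*The operator $\mathcal D$ is Fredholm. Let $n_{\lambda\pm}$ be the number of irreducible summands of $\mathrm{Hom}(V_{\lambda\pm},V'_{\lambda\pm})$, and let lower case letters denote dimensions. Then*
$$-\operatorname{ind}\mathcal D=\sum_\lambda\Big(\sum_\pm n_{\lambda\pm}+v_\lambda w'_\lambda+w_\lambda v'_\lambda-2v_\lambda v'_\lambda\Big)-\sum_p(v_{p+}-v_{p-})(v'_{p+}-v'_{p-}).\tag{2.9}$$

*Proof.* Expand $\|\mathcal Du\|^2$ for a pair $u$, and integrate by parts in the rows $N,\tilde N$. By (2.1) this gives the integral in (2.8), plus boundary terms $\langle\sigma\cdot(T'u-uT),u\rangle$. The poles contribute nothing to these, because $u$ differs from an invariant vector by $o(|s-\lambda|^{1/2})$.

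For the other rows use the identity $\tilde\Xi_A\tilde\Xi_C^*+\Xi_C^*\Xi_A=\delta_{AC}(\Xi_1^*\Xi_1+\Xi_2^*\Xi_2)$ and its polarization. The terms mixing $\Xi$ and $\Xi'$ are scalar in the doublet index. The traceless parts of the remaining terms cancel the boundary terms, by (2.3) and (2.4). We note for later use that if (2.4) failed for $\mathcal B$, the traceless part of $\mathcal D_A^*\mathcal D_Cu$ would be $u_\lambda$ composed with the defect, up to sign.

By (2.8) the range is closed and the kernel is finite dimensional. To find the index, bisect each subinterval, impose Dirichlet conditions at all endpoints, and discard the finite dimensional rows and the bounded potentials. What remains is a sum of scalar operators $\partial_s+a/s$, with $a=j$ or $a=-j-1$. Each is injective, and has a one dimensional cokernel exactly when $a=j$.

If $m$ is the rank of $\mathrm{Hom}(V,V')$, a half interval thus contributes $-(m+n_{\lambda\pm})$ at a marked point and $-2m$ at a cut. Restoring the finite dimensional pieces gives (2.9). ∎

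**Lemma 2.10.** *Suppose $u$ is continuous on each closed subinterval and satisfies (2.5). Suppose that, on each open subinterval, the differential operator underlying $q$ sends $u$ into $L^1$. Then $u\in\mathcal U$.*

*Proof.* On a subinterval, let $u_0\in H^1$ be the variational solution of the same equation with the same boundary values. Then $|u-u_0|^2$ is convex and vanishes at both endpoints. ∎

Fix a representation. Let $\nabla_s$ and $T_j$ vary by $L^2$ endomorphisms, and let $B,Q$ vary freely. A variation $Y$ is a pair $Y_1,Y_2\in H(\mathcal B,\mathcal B)$, either of which determines the other. With the norm $\|Y\|=\|Y_1\|$ and the $SU(2)$ action, the data form a flat hyperkähler space.

The gauge group consists of the unitary $g$ with $g-1\in\mathcal U(\mathcal B,\mathcal B)$. Its infinitesimal action is $u\mapsto(\mathcal D_1u,\mathcal D_2u)$, and the bow equations are its moment map equations. Since $\mathcal D$ has closed range, the usual slice argument shows that the quotient is a hyperkähler manifold wherever the action is free. Its tangent space is
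$$\{Y:\mathcal D_A^*Y_C=0\text{ for all }A,C\}\cong\ker\mathcal D^*.\tag{2.11}$$
The automorphisms of the representation, modulo gauge, form the group $K$. It is the product of the groups $U(W_\lambda)$ and the equivariant unitary groups of the spaces $(\operatorname{im}\iota_\pm)^\perp$.

## 3. The Small Bow

In the cyclic case the small representation has rank one and no marked points. In the dihedral case it has rank two, and only the ends are marked, with $V_\lambda=\mathbb C$, $W_\lambda=0$ and $\iota$ onto. Thus a dihedral small solution has irreducible poles at both ends. By (2.3) and (2.4) its Nahm matrices are traceless.

We write $R_x$ for the small solution at $x\in X$, $t_j$ for its Nahm matrices, and $\xi=n,\tilde n,b,\tilde b$ for its rows.

**Lemma 3.1.** *The kernel of $q$ on $\mathcal U(R_x,R_x)$ consists of the constant scalars, and $X$ is a smooth 4-manifold. For $x\neq y$, the operator $\mathcal D$ on $\mathcal U(R_y,R_x)^2$ is invertible.*

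*Proof.* In the cyclic case $b$ vanishes at no more than one cut, so the first assertion is clear. In the dihedral case put $\beta=t_1+it_2$, and let $\nu_p^{\mathbb C}$ be the corresponding component of $\nu_p$. By (2.3),
$$\nu_p^{\mathbb C}-\beta(p-)=\tilde b_1b_1,\qquad \nu_p^{\mathbb C}-\beta(p+)=b_1\tilde b_1.$$
Hence the eigenvalues $\pm z$ of $\beta$ are constant along the whole bow. After a rotation, $\nu_p^{\mathbb C}\neq\pm\nu_{p'}^{\mathbb C}$ for $p\neq p'$. Then $b_1$ is invertible at all but at most one cut.

If $q(u)=0$, then $u$ is scalar at both ends, hence scalar on each side of that cut. If the two scalars differed, then $b=0$ and $\beta$ would be scalar there. This is impossible, since $\beta$ there is conjugate to its values near a pole.

By (2.9) the index is zero. So $\ker\mathcal D^*$ has complex dimension two when $x=y$. For general $x,y$, a nonzero $u$ with $q(u)=0$ has $u^*u$ scalar, and is therefore a multiple of a gauge equivalence. ∎

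Use the gauge transformations equal to $1$ at $s=0$. The space of small solutions is then a principal bundle over $X$, with a natural anti-self-dual connection [GN92]. Let $R_s$ and $R_\lambda$ be the associated bundles, so that $R_{\lambda\pm}=M_\lambda\otimes R_\lambda$. We identify nearby $R_s$ by $\nabla_s$.

The spinor bundle $S^+$ is trivial. On a bundle with anti-self-dual connection, the Dirac operator therefore has two components $D_1,D_2$, taking sections to $S^-$-valued sections. They satisfy $D_A^*D_C=\delta_{AC}\Delta$, where $\Delta=\nabla^*\nabla$.

The operator $D_1$ is a multiple of $\bar\partial$ for the complex structure in which every $\xi_1$ is holomorphic, and the same holds after any rotation. So $[D_A,\xi_C]$ is skew in $A,C$. Taking adjoints, we obtain
$$[D_A,\xi_C]=\epsilon_{AC}\kappa_\xi,\qquad[D_A^*,\xi_C]=\delta_{AC}\gamma_\xi,\qquad[\Delta,\xi_C]=\gamma_\xi D_C=\sum_A\epsilon_{AC}D_A^*\kappa_\xi.\tag{3.2}$$
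Here $\epsilon_{12}=1$, $\gamma_\xi=\kappa_{\tilde\xi}^*$ and $\gamma_{\tilde\xi}=-\kappa_\xi^*$. The components of $\kappa$ and $\gamma$ are variations of the small solution along tangent vectors. By (2.11),
$$\mathcal D_A^*\kappa=0,\qquad\mathcal D_A^*\gamma=0.\tag{3.3}$$

**Lemma 3.4.** *Let $d=d(x,y)\to0$, and let $\tau\in\mathcal U(R_y,R_x)$ be parallel transport along the short geodesic. For bounded functionals $k$,*
$$q^{-1}k=d^{-2}k(\tau)\,\tau+O(d^{-1}).$$

*Proof.* We have $\mathcal D_1\tau=d\,Y_1+O(d^2)$ for a unit tangent vector $Y$. So $q(\tau)=d^2+O(d^3)$ and, by (2.11), $q(\tau,u)=O(d^2)\|u\|$. On a complement of $\tau$, the form $q$ is uniformly positive by Lemma 3.1. Solve the resulting block system. ∎

**Lemma 3.5.** *At a cut of a dihedral small solution, $|b|^2\leq C(1+|t(p-)|+|t(p+)|)$. Let $m(s)$ be the largest eigenvalue of $t_3$. If $m(p-)\geq m(p+)$ and $m(p-)>0$, then $m'(p-)\leq0$. Symmetrically, if $m(p+)\geq m(p-)$ and $m(p+)>0$, then $m'(p+)\geq0$.*

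*Proof.* If both right sides of (2.3) vanish, then $(b_1^*b_1)^2=b_1^*b_2b_2^*b_1=0$, and so $b=0$. The bound follows by homogeneity.

Near the cut $\mathcal D_1\beta=0$, so $q\beta=0$. Taking adjoints and rotating gives $qt_3=0$. At $p-$ this reads
$$t_3'=\sum_A\Big(b_A^*\,t_3(p+)\,b_A-\tfrac12\{b_A^*b_A,\,t_3(p-)\}\Big).$$
Evaluate on the top eigenvector of $t_3(p-)$. The argument at $p+$ is the same. ∎

The next proof uses the Basu–Harvey–Terashima flow; see [Bie15].

**Proposition 3.6.** *Moving a cut changes $X$ by a hyperkähler isometry, which preserves the eigenvalues of $\beta$ and of all its rotations.*

*Proof.* The cyclic case is explicit. In the dihedral case define $t^\pm$ in terms of $b$ by (2.3), and let $b$ evolve by
$$b_1'=b_1t_3^--t_3^+b_1,\qquad b_2'=t_3^+b_2-b_2t_3^-.$$
This flow is $SU(2)$ covariant. Indeed, the rotations of $[n_1,b_1]=[\tilde n_1,b_1]=0$ span six equations. Four of them are rotations of the identity $\beta^+b_1=b_1\beta^-$, and the other two are the flow. Both $b_1$ and $\tilde b_1$ commute with $n_1$, hence so do $\beta^\pm$. By covariance, $t^\pm$ solve (2.1).

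As we flow to the right, $t^+$ follows the given solution. Lemma 3.5 and its rotations bound $t^-$ and $b$, so the flow exists up to the new position of the cut. Flowing to the left gives the inverse map.

The complex symplectic form is $\int\operatorname{tr}\delta n_1\wedge\delta\tilde n_1+\sum_p\operatorname{tr}\delta b_1\wedge\delta\tilde b_1$, and on solutions it is invariant under complex gauge transformations. Use these to make $n_1=\partial_s$ between the old and new positions. Then $b_1,\tilde b_1$ are constant and that interval contributes nothing. So the form is preserved, and by rotation so are all three Kähler forms. ∎

## 4. Asymptotics of the Small Bow

In the dihedral case let $\delta(s)$ be the distance to the ends of the bow. In the cyclic case set $\delta=1$.

**Proposition 4.1.** *There is a proper function $r$ on $X$ and, for large $r$, a submersion $\mathbf x$ with $|\mathbf x|=r$ and a hermitian involution $\Theta$ of $R_s$, parallel along the bow. In the cyclic case $\mathbf x\in\mathbb R^3$ and $\Theta=1$. In the dihedral case $\Theta$ is traceless, and $(\mathbf x,\Theta)$ is defined up to a common sign. They have the following properties.*

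1. $|t-\mathbf x\Theta|\leq C\delta^{-1}e^{-cr\delta}$.
2. *Each unit tangent vector $Y$ is within $O(r^{-1/2})$ of a variation $Y^0$ that fixes $b$ and changes $(\nabla_s,t_j)$ by $(ic_0\Theta,c_j\Theta)$, with $c\in\mathbb R^4$. Moreover $\sup|Y|\leq Cr^{1/2}$, $Y-Y^0\to0$ uniformly where $\delta$ is bounded below, and $d\mathbf x(Y)=(c_1,c_2,c_3)+o(1)$.*
3. *The curvature of $R_s$ is $O(r^{-2})$, uniformly in $s$. The Riemann curvature is $O(r^{-3})$.*
4. *The components of the fibres of $\mathbf x$ are circles whose lengths have a positive limit. Around them, suitably oriented, the holonomy of $R_s$ tends to $e^{2\pi is\Theta/l}$ uniformly in $s$, and that of $TX$ tends to $1$.*

*Proof.* In the cyclic case $t=\mathbf x$. The connection on $R_s$ is $d+i\eta_s-ih_sh^{-1}(d\theta+\omega)$, where $h_s=s+\sum_{p<s}(2|\mathbf x-\nu_p|)^{-1}$ and $d\eta_s=*dh_s$. Everything follows from this and (1.1). We turn to the dihedral case.

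(1) The traceless part of the matrix $(\operatorname{tr}t_it_j)$ is constant along the bow, since it is determined by the eigenvalues of the rotations of $\beta$. Rotate so that it is diagonal. In parallel frames we then have $t_j=\frac12f_j\sigma_j$, with $f_3'=-f_1f_2$ and cyclic permutations. The differences $f_i^2-f_j^2$ are constant along the bow. Order the axes so that $f_1^2\leq f_2^2\leq f_3^2$, and set
$$4r^2=f_3^2-\tfrac12(f_1^2+f_2^2),\qquad\mathbf x=(0,0,r),\qquad\Theta=\operatorname{sign}t_3.$$

On the first interval $f=a(\mathrm{cn},\mathrm{dn},1)/\mathrm{sn}$, evaluated at $as$, where $a^2=f_3^2-f_1^2$. This is the solution used in [AH88]; for $a=0$ it is read as $f_j=1/s$. The last interval is its mirror image. Let $\delta_0$ be half the length of the shorter of these two intervals. Since there is no second pole inside the first interval, all $f_j\geq0$ on $(0,\delta_0]$. There $f_3\geq\max(2r,1/s)$ and $(f_1+f_2)'=-f_3(f_1+f_2)$. Hence $f_1+f_2\leq Ce^{-rs}/s$.

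On each interval $|f_3|''=|f_3|(f_1^2+f_2^2)$. Suppose the maximum of $|f_3|$ over $\{\delta\geq\delta_0\}$ occurs at a cut. By Lemma 3.5 and convexity, $|f_3|$ is then constant on the adjacent interval, and so equals its least possible value $2r$. Thus the maximum is always attained at $\delta=\delta_0$. This proves (1). Together with Lemma 3.5 it shows that $r$ is proper. For large $r$ the third axis is a simple eigendirection, so $\mathbf x$ is smooth.

Below, "diagonal" and "off-diagonal" refer to $\Theta$. Apply $\beta(p+)b_1=b_1\beta(p-)$ after two generic rotations. It shows that $b_{\rm off}$ is exponentially small. So, near the cuts, the solution is exponentially close to the direct sum of two rank one solutions with $t=\pm\mathbf x$. For these, $|b|^2\sim2r$.

(2) Let $u\in\mathcal U(R_x,R_x)$ with $u(0)=0$, and let $u^\circ$ be its traceless part, which vanishes at both ends. From (2.8),
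$$\sup|u|+\sup\delta^{-1/2}|u^\circ|+r\|u_{\rm off}\|_{L^2}+r^{1/2}\sup|u_{\rm off}|+r^{1/2}\sum_p|u_{\rm diag}(p+)-u_{\rm diag}(p-)|\leq Cq(u)^{1/2}.\tag{4.2}$$
The pairing $\langle Y_C^0,\mathcal D_Au\rangle$ is a combination of the jumps of $\operatorname{tr}\Theta u$ and the integrals $\int\operatorname{tr}[\Theta,t_j]u^\circ$. By (1) and (4.2) it is $O(r^{-1/2})q(u)^{1/2}$. So projection onto the tangent space changes $Y^0$ by $O(r^{-1/2})$. Since $\dim X=4$, every tangent vector arises in this way.

Let $\eta=\min(\delta,\delta_0)$. Glue the ends of the bow to form a cyclic bow, and let $\mathcal D^0$ be the operator between the two rank one solutions at $\pm\mathbf x$. It is invertible by Lemma 3.1, and its form $q$ dominates $r^2\|\cdot\|^2_{L^2}$. Up to exponentially small terms at the cuts,
$$|\mathcal D^{0*}(\eta Y_{\rm off})|\leq C|Y_{\rm off}|+Ce^{-cr\delta}|Y|.$$
Hence $\|\eta Y_{\rm off}\|\leq Cr^{-3/2}$. By interpolation,
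$$\|\eta^\alpha Y_{\rm off}\|\leq Cr^{-\frac12-\alpha},\qquad0\leq\alpha\leq1.\tag{4.3}$$
The pointwise bounds follow from the equation $\mathcal D^*Y=0$ on intervals of length $1/r$, using Lemma 2.2 at the ends. Where $\delta$ is bounded below, the diagonal part of $Y$ has exponentially small derivative. The formula for $d\mathbf x$ follows by differentiating $\operatorname{tr}t_it_j$ at an interior point.

(3) For unit tangent vectors $Y,Y'$, consider the functional $m(u)=\langle Y'_C,[Y_A,u]\rangle$. Split each of the three factors into diagonal and off-diagonal parts. There are three kinds of nonzero terms.

- All three factors are diagonal. Only the cuts contribute, by $O(r^{-1})$ times the jumps of $u$.
- Only $u$ is diagonal. We use (4.3) with $\alpha=\frac14$ on the intervals and $\alpha=1$ at the cuts.
- The factor $u$ is off-diagonal. The term is at most $Cr^{-1/2}(\|u_{\rm off}\|_{L^2}+r^{-1/2}\sup|u_{\rm off}|)$.

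By (4.2), $|m(u)|\leq Cr^{-3/2}q(u)^{1/2}$. Differentiating $\mathcal D^*Y'=0$ now shows that the second fundamental form of $TX\subset H$ is $O(r^{-3/2})$.

The curvature $F$ of the principal bundle, evaluated on $Y,Y'$, solves $qF=m$, where $m$ is a combination of these functionals. So $q(F)\leq Cr^{-3}$. The Gauss equation expresses the Riemann curvature through terms $m(F)$ and the square of the second fundamental form. It is therefore $O(r^{-3})$.

By (4.2), $F_{\rm off}$ and the jumps of $F_{\rm diag}$ are $O(r^{-2})$. To estimate $F_{\rm diag}(s_0)$, test $qF=m$ with $u=\min(s,s_0)$ and with $u=g\Theta$. Here $g$ is the continuous piecewise linear function vanishing at the ends, with a unit corner at $s_0$. Then $m(u)=O(r^{-2})$ by (4.3) with $\alpha=\frac12$, and $\|[t,u]\|_{L^2}=O(r^{-1/2})$ by (1). The derivative term in $q(F,u)$ is $\operatorname{tr}F(s_0)$, respectively $\operatorname{tr}\Theta F(s_0)$, up to the jumps. Hence $F(s_0)=O(r^{-2})$.

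(4) Where $\delta$ is bounded below, $\nabla\Theta=O(r^{-1})$. So the eigenline $\Theta=1$ has curvature $O(r^{-2})$. Compare its connections at two values of $s$ in one interval. After normalization, their difference is a real one-form $\vartheta$ with $\vartheta(Y)=c_0+o(1)$ and $d\vartheta=O(r^{-2})$.

The period of $\vartheta$ on a fibre is comparable to the length of the fibre, and its logarithm has gradient $O(r^{-2})$. So the period tends to some $\ell>0$, and the lengths converge.

The holonomy of $R_s$ is asymptotically diagonal, and on each interval it varies like $e^{i\ell s\Theta}$. It has no jump at a cut in the limit, because $|\nabla b|=O(r^{-1/2})$ while the diagonal entries of $b$ have size $r^{1/2}$. Near an end it differs by $O(\delta^{1/2})$ from its value at that end, which is $1$ at $s=0$ and is scalar at $s=l/2$. So the limit is $e^{i\ell s\Theta}$, and $\ell\in\frac{2\pi}l\mathbb Z$.

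To find $\ell$, rotate so that the eigenvalue $z$ of $\beta$ has size $r$ near a given distant point. Let $g$ be a bump function of integral one inside an interval. Adding $i\varepsilon g\beta/z$ to $n_1$ preserves the complex bow equations. Project this variation to the tangent space, obtaining a vector field $Y$ with $\vartheta(Y)=2/l+o(1)$.

The projection changes the variation by an infinitesimal complex gauge transformation. So the flow of $Y$ at time $\varepsilon$ is complex gauge equivalent to the modified data. At $\varepsilon=\pi$ these are equivalent to the original data, by the exponential of $i\pi(\beta/z)\int_0^sg$. A complex equivalence lies in $\ker\mathcal D_1$, so the orbit closes, by Lemma 3.1.

Push this loop into one fibre along lifts of straight segments to $\ker\vartheta$. The homotopy has bounded area, so Stokes' theorem gives $2\pi/l\in\ell\mathbb Z$. Thus $\ell=2\pi/l$.

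Finally, $TX$ is asymptotically parallel in $H$ and close to the span of the $Y^0$. These are fixed by the limiting holonomy of $H$. ∎

We also record the behavior at an end $\lambda$ of the dihedral bow. The explicit solution gives $t=\rho/(s-\lambda)+O(s-\lambda)$, locally uniformly on $X$. Every tangent vector $Y$ vanishes at $\lambda$, since its limit is scalar by Lemma 2.2 and traceless by (2.11).

**Corollary 4.4.** *The holonomy eigenvalues of an instanton $E$ converge at infinity. Suppose $s$ is neither resonant nor an end. Then $\Delta$ on $E\otimes R_s$ is invertible on $L^2$, and its inverse preserves rapid decay. The $L^2$ kernel of $D^*=(D_1^*,D_2^*)$ is finite dimensional, decays exponentially, and varies smoothly with $s$.*

*Proof.* By Proposition 4.1, $X$ is complete and has bounded geometry. So $|F_E|\to0$, by $\epsilon$-regularity. The trace of a power of the holonomy is a function on the exterior of a ball in $\mathbb R^3$. Its gradient is bounded by a multiple of the integral of $|F_E|$ over the fibre, so it is bounded and in $L^2$. By the Sobolev inequality, the function differs from a constant by a Lipschitz $L^6$ function. Hence it converges.

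For nonresonant $s$, the holonomies of $E\otimes R_s$ and $S^-\otimes E\otimes R_s$ have no eigenvalue near $1$ at large radius. So $\Delta$ and, by the Weitzenböck formula, $DD^*$ are bounded below by a positive constant outside a compact set. The remaining statements are standard consequences, using Agmon's weighted estimate and the boundedness of $\partial_s\nabla$. ∎

Since $X$ is Ricci flat with cubic volume growth, its scalar Green's function is bounded by $C(d^{-2}+d^{-1})$ [LY86]. By Kato's inequality, for *every* $s$ the operator
$$G_s=\lim_{\mu\downarrow0}(\Delta+\mu)^{-1}$$
on $E\otimes R_s$ has a kernel with the same bound. For compactly supported $\phi$, $G_s\phi$ is the unique solution of $\Delta u=\phi$ that tends to zero at infinity, and $\|\nabla G_s\phi\|^2=\langle G_s\phi,\phi\rangle$. It follows that $G_s$ is locally continuous in $s$, and that $\nabla G_s\phi$ is continuous in $L^2$. Hence
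$$P_s=1-\sum_AD_AG_sD_A^*,$$
the projection onto the $L^2$ kernel of $D^*$, is strongly continuous in $s$. This includes the resonant points and the ends.

## 5. The Up Transform

Let $\mathcal B$ be a bow solution. The spaces $\mathcal U_x=\mathcal U(\mathcal B,R_x)$ and $H_x=H(\mathcal B,R_x)$ form Hilbert bundles over $X$, with anti-self-dual connections. The rows of $H_x$ are indexed by the $\xi$ and the $\tilde Q$. We call the latter the $W$ rows; they are the spaces $\mathrm{Hom}(W_\lambda,R_\lambda)$. The relations (3.2) hold with $\mathcal D_C$ in place of $\xi_C$, where $\kappa=\gamma=0$ in the $W$ rows.

At distance more than $C/r$ from $\Lambda$, the potential in (2.8) is at least $cr^2|u|^2$. Together with Proposition 4.1(2), this gives, for large $r$,
$$r^2\|u\|_{L^2}^2+r\sup|u|^2+r^2\|\gamma u\|^2\leq Cq(u).\tag{5.1}$$

The solution $\mathcal B$ is regular exactly when $q$ is positive definite for every $x$. In that case $\ker\mathcal D^*$ is a subbundle of $H$ of finite rank. Define $E=\mathrm{Up}(\mathcal B)$ to be its dual, with the induced connection. Let $\chi\in\Gamma(E\otimes H)$ be $1/2\pi$ times the tautological section. Contracting over $H$ gives $\langle\chi,\chi\rangle_H=1_E/4\pi^2$. Put
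$$\psi=q^{-1}\gamma^*\chi\in\Gamma(S^-\otimes E\otimes\mathcal U).$$

**Proposition 5.2.** *$E$ is anti-self-dual, $|\nabla\chi|=O(r^{-1})$ and $|F_E|=O(r^{-2})$. Moreover*
$$D_A\chi=\mathcal D_A\psi,\qquad\mathcal D_A^*\chi=0,\qquad D_A^*\psi=0,\qquad\Delta\chi=\gamma\psi.\tag{5.3}$$

*Proof.* By definition, $\nabla\chi$ is orthogonal to $\ker\mathcal D^*$. Differentiating $\mathcal D_A^*\chi=0$ gives $\mathcal D_A^*D_C\chi=\delta_{AC}\gamma^*\chi$. This proves the first equation.

Hence $\langle D_A\chi,D_C\chi\rangle_H=\delta_{AC}\,q(\psi,\psi)$. This tensor is $SU(2)$ invariant, so its skew part is anti-self-dual. By the Gauss equation, $E$ is anti-self-dual. The estimates follow from (5.1) and Proposition 4.1(3).

Applying $D_C^*$ to the first equation gives $\delta_{AC}(\Delta\chi-\gamma\psi)=\mathcal D_AD_C^*\psi$. Take $A\neq C$, and then $A=C$. ∎

**Lemma 5.4.** *Away from $\Lambda$, the components of $\chi$ decay faster than any power of $r$. For $u\in\mathcal U(\mathcal B,\mathcal B)$, $\|\chi u\|_H\to0$ at infinity. Every resonant point of $E$ lies in $\Lambda$.*

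*Proof.* Fix $y\in X$ and $Z\in\mathcal U(R_y,\mathcal B)$. For $w\in\mathcal U(R_y,R_x)$, (2.6) gives
$$\langle\chi Z,\mathcal D_Aw\rangle=-\langle\chi,w\,\mathcal D_AZ^*\rangle.$$
Since $\mathcal D$ is invertible on $\mathcal U(R_y,R_x)^2$, (5.1) yields
$$\|\chi Z\|\leq Cr^{-1/2}\|\chi\|_{\operatorname{supp}Z}.$$
Iterating on nested sets proves the first assertion in $L^2$, and the equation $\mathcal D^*\chi=0$ makes it pointwise. The second assertion follows because $u$ is a uniform limit of sums $\sum Z_iZ_i'^*$.

Since $\nabla\chi=O(r^{-1})$, the section $\chi$ is asymptotically fixed by the holonomy of $E\otimes H$. It concentrates at $\Lambda$, so the last assertion follows from Proposition 4.1(4). ∎

We regard $\psi_s$ as a linear map from $V_s$ to sections of $S^-\otimes E\otimes R_s$, and similarly for $\psi_\lambda$ and the rows of $\chi$. The identity in the next proof is the analogue of one due to Osborn [Osb81].

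**Lemma 5.5.** *The maps $\psi_s$, $\psi_\lambda$, $(\chi^1_s,\chi^2_s)$ for $s\notin\Lambda$, and $\chi_W$ are injective.*

*Proof.* Let $f=q^{-1}$, and let $\gamma_a$ be the components of $\gamma$ in a unitary frame of $S^-$. By (3.2), $\mathcal D_1$ is harmonic as a section over $X$, and
$$D_Aq=-\gamma^*\mathcal D_A,\qquad\Delta q=-\sum_a\gamma_a^*\gamma_a.$$
Therefore
$$\Delta f=-f(\Delta q)f-2\sum_if(\nabla_iq)f(\nabla_iq)f=\sum_af\gamma_a^*\Big(1-\sum_A\mathcal D_Af\mathcal D_A^*\Big)\gamma_af.$$
For $e\neq0$ in $V_s$ or $V_\lambda$, let $\mathrm{ev}(u)=u(s)e$ and $g=\operatorname{tr}(\mathrm{ev}\,f\,\mathrm{ev}^*)$. The display says that $\Delta g=4\pi^2|\psi_se|^2$. The function $g$ is positive, and it tends to zero by (5.1). So it is not harmonic, and $\psi_se\neq0$.

If $\chi_s^1e=\chi_s^2e=0$, then $\gamma_n$ and $\gamma_{\tilde n}$ annihilate $\psi_se$. By Proposition 4.1(2) they are jointly injective for large $r$. Unique continuation gives $\psi_se=0$.

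If $\chi_We=0$, then (5.3) gives $\psi_\lambda\tilde Q_Ae=0$, so $\tilde Qe=0$. Then $\mathrm{Hom}(\mathbb Ce,R_\lambda)\subset\ker\mathcal D^*$. The components of $\chi$ span that kernel, so $e=0$. ∎

## 6. The Green's Function

We write $\dagger$ for the pointwise adjoint over $X$. Kernels are composed with differential operators as the corresponding operators would be. Thus $gD_A^*$ involves derivatives of $g(x,y)$ in $y$.

The next theorem extends the formula of [CFGT78] on $\mathbb R^4$ and Page's formula [Pag79] on $TN_k$. For trivial $E$ it gives the Green's function of $X$ itself.

**Theorem 6.1.** *Let $E=\mathrm{Up}(\mathcal B)$ and $x\neq y$. Then $s\mapsto G_s(x,y)$ belongs to $\mathrm{Hom}(E_y,E_x)\otimes\mathcal U(R_y,R_x)$, and*
$$q(G(x,y),u)=\langle\chi(x),u\chi(y)\rangle_H\quad\text{for all }u\in\mathcal U(R_y,R_x).\tag{6.2}$$
*In each row $\xi$,*
$$\chi(x)\psi(y)^\dagger=G\gamma-\sum_A(\mathcal D_AG)D_A^*.\tag{6.3}$$

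*Proof.* Let $k(u)$ be the right side of (6.2). Put $g=q^{-1}k$ and $h=\chi(x)\psi(y)^\dagger$. By (5.3) and (2.6),
$$(kD_A^*)(u)=\langle\chi(x),u\,\mathcal D_A\psi(y)\rangle=-\langle\chi(x),(\mathcal D_Au)\psi(y)\rangle.$$
That is, $kD_A^*=-\mathcal D_A^*h$.

By (3.2), $\mathcal D_A^*$ commutes with right composition by $D_A^*$, and $(\mathcal D_Cg)D_C^*=\mathcal D_C(gD_C^*)+g\gamma$. Hence
$$\mathcal D_A^*\big((\mathcal D_Ag)D_A^*\big)=kD_A^*,\qquad\mathcal D_A^*\big((\mathcal D_Cg)D_C^*\big)=\mathcal D_A^*(g\gamma)\quad(C\neq A).$$
Since $\ker\mathcal D^*=0$ by Lemma 3.1, we obtain (6.3) with $g$ in place of $G$.

Compose this on the right with $D_A$. The left side vanishes because $D_A^*\psi=0$. Therefore
$$g\gamma D_A=(\mathcal D_Ag)\Delta=\mathcal D_A(g\Delta)+g\gamma D_A.$$
So $g\Delta=0$ for $y\neq x$. By Lemma 3.4, $g_s$ has the singularity $1/(4\pi^2d^2)$ at $y=x$. By (5.1), it tends to zero as $y\to\infty$. Thus $g_s-G_s$ extends harmonically across $x$, and it vanishes by the maximum principle. ∎

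**Corollary 6.4.** *Every isomorphism $\mathrm{Up}(\mathcal B)\cong\mathrm{Up}(\mathcal B')$ comes from a unique isomorphism of bow solutions. Every parallel splitting of $\mathrm{Up}(\mathcal B)$ comes from a splitting of $\mathcal B$.*

*Proof.* Identify the two instantons. By (6.3), $\chi^A_s(x)\psi_s(y)^\dagger=\chi_s'^A(x)\psi'_s(y)^\dagger$. Lemma 5.5 then gives a unique linear isomorphism $U_s$ with
$$\psi_s=\psi_s'U_s,\qquad\chi_s'^A=\chi^A_sU_s^*.$$
By (5.3), $\chi_\xi-\chi'_\xi U$ is harmonic. It decays by Lemma 5.4, so it is zero. Hence $U_s^*U_s=1$. The first equation of (5.3) shows that $U$ intertwines $\nabla_s$, $T$ and $B$.

In the limit $s\to\lambda\pm$, we get
$$(1\otimes\psi_\lambda)\iota_\pm^*=(1\otimes\psi'_\lambda)\iota_\pm'^*U_{\lambda\pm}.$$
Since $\psi_\lambda$ and $\psi'_\lambda$ are injective, this gives a unitary $U_\lambda$ compatible with the $\iota_\pm$.

The point masses at $\lambda$ in (6.2) give $\chi_W(x)\chi_W(y)^\dagger=\chi'_W(x)\chi'_W(y)^\dagger$. So $\chi_W=\chi_W'U_W$ for a unique unitary $U_W$, and by (5.3) it intertwines $Q$.

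For the last statement, apply the first to the involution defining the splitting. ∎

## 7. The Down Transform

Now let $E$ be any instanton for which no cut is resonant. Let $\Lambda$ be a finite set that contains the resonant points and the ends, and contains no cut.

For $s\notin\Lambda$, let $V_s$ be the $L^2$ kernel of $D^*$ on $S^-\otimes E\otimes R_s$, and let $\psi_s$ be its inclusion. Define $V_\lambda$ and $\psi_\lambda$ in the same way, using $R_\lambda$. As in [CLS3], put
$$\Xi_A=\psi^*\xi_A\psi,\qquad\chi_\xi=G\gamma_\xi\psi.$$
This defines $\nabla_s$, $T$ and $B$. Away from $\Lambda$, Corollary 4.4 justifies all the integrations by parts below.

**Lemma 7.1.** *Away from $\Lambda$, equations (2.1), (2.3), (5.3) and (6.3) hold, and*
$$\mathcal D_1^*\mathcal D_1G=\sum_\xi G\gamma_\xi\Big(1-\sum_AD_AGD_A^*\Big)\gamma_\xi^*G=\sum_\xi\chi_\xi\chi_\xi^*.\tag{7.2}$$
*The first equality in (7.2) also holds for $G^\mu=(\Delta+\mu)^{-1}$, $\mu>0$, at all interior points. In particular $\mathcal D_1^*\mathcal D_1G^\mu\geq0$.*

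*Proof.* By (3.2),
$$\mathcal D_A\psi=(1-P)\xi_A\psi=D_AG\gamma\psi=D_A\chi.$$
Consequently $\Xi_A^*\Xi_C=\psi^*\xi_A^*\xi_C\psi-\delta_{AC}\chi_\xi^*\Delta\chi_\xi$. The traceless parts of this identity transfer (2.1) and (2.3) from $\xi$ to $\Xi$.

Next,
$$\Delta(\tilde\xi_C\chi_\xi-\chi_\xi\tilde\Xi_C)=[\tilde\xi_C,\gamma_\xi]\psi+\gamma_{\tilde\xi}D_C\chi_\xi+\gamma_\xi D_C\chi_{\tilde\xi}.$$
The last two terms cancel in the sum over $\xi$, since conjugating twice changes the sign. So $\Delta\mathcal D_A^*\chi=(\mathcal D_A^*\gamma)\psi$, including the boundary terms at the cuts. This vanishes by (3.3). As $\chi$ decays, $\mathcal D_A^*\chi=0$.

We have $\mathcal D_AG=G[\Delta,\xi_A]G=G\gamma D_AG$. Substituting this into $\chi\psi^*=G\gamma P$ gives (6.3).

Finally let $L_\xi=[\Delta,\xi_1]=\gamma_\xi D_1=-D_2^*\kappa_\xi$. Then
$$[\xi_1^*,GL_\xi G]=G\big([\xi_1^*,L_\xi]-L_\xi^*GL_\xi-L_\xi GL_\xi^*\big)G,\qquad[\xi_1^*,L_\xi]=\kappa_\xi^*\kappa_\xi-D_2^*[\xi_1^*,\kappa_\xi].$$
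Sum over $\xi$. The terms $[\xi_1^*,\kappa_\xi]$ and the boundary terms combine to $\mathcal D_1^*\kappa=0$. Use the second expression for $L_\xi$ in $L_\xi^*GL_\xi$, and the first in $L_\xi GL_\xi^*$. This gives (7.2).

The computation is unchanged for $G^\mu$, and $1-DG^\mu D^*=\mu(DD^*+\mu)^{-1}\geq0$. ∎

The next proposition is the central estimate.

**Proposition 7.3.** *For every compact $\Omega\subset X$ and every $m$, $\int\|\chi_s\|^2_{C^m(\Omega)}ds<\infty$. For $\lambda\in\Lambda$, the distribution*
$$J_\lambda=-\sum_\pm\pm\lim_{s\to\lambda\pm}\partial_s\operatorname{tr}_{M_\lambda}G_s$$
*exists. It is a smooth positive semidefinite kernel, harmonic in each variable.*

*Proof.* Let $\phi$ be a section of $E\otimes R_\lambda$ supported in a fixed compact set. Put $g(s)=\langle(\operatorname{tr}_{M_\lambda}G_s)\phi,\phi\rangle$, and define $g^\mu$ similarly. Near $\lambda$, (7.2) reads
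$$-g''+\sum_j\big\langle(\operatorname{tr}_{M_\lambda}[t_j,[t_j,G_s]])\phi,\phi\big\rangle=\sum_A|(\chi_s^A)^*(1\otimes\phi)|^2.$$
Both $g$ and the second term are bounded by $C\|\phi\|^2_{L^2}$, and the same holds for $G^\mu$, uniformly in $\mu$. At an end, one sees this by moving both commutators onto $1\otimes\phi\phi^\dagger$. That kernel commutes with $\rho$, and $t-\rho/(s-\lambda)=O(s-\lambda)$.

Thus $(g^\mu)''\leq C\|\phi\|^2$. At an interior point $\lambda$, the function $g^\mu$ is differentiable. At an end, $(g^\mu)'\to0$ by dominated convergence: $G^\mu_s\phi$ decays exponentially, uniformly in $s$, while $\partial_s\nabla$ is $O(r^{1/2})$ and tends to zero pointwise. In that case we extend $g^\mu$ and $g$ evenly. In both cases $g^\mu-C\|\phi\|^2(s-\lambda)^2$ is concave across $\lambda$. Letting $\mu\to0$, so is $g-C\|\phi\|^2(s-\lambda)^2$.

The derivative of a bounded concave function is bounded on smaller intervals. So $J_\lambda$ exists, is nonnegative, and
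$$\langle J_\lambda\phi,\phi\rangle+\sum_A\int|(\chi_s^A)^*(1\otimes\phi)|^2ds\leq C\|\phi\|_{L^2}^2.$$
Sum this over an orthonormal basis of $H_0^3$ of a ball, whose inclusion in $L^2$ is Hilbert–Schmidt. We find that $\|\chi_s\|_{H^{-3}}$ is square integrable in $s$. Interior estimates for $D^*\psi=0$ and $\Delta\chi=\gamma\psi$ give the first assertion.

For compactly supported $\phi$ we have $G_s\Delta_\lambda\phi=\phi-G_s(\Delta_s-\Delta_\lambda)\phi$. The right side is weakly differentiable at $s=\lambda$, with derivative zero at an end. Hence $J_\lambda\Delta_\lambda=0$, and by symmetry $\Delta_\lambda J_\lambda=0$. ∎

**Proposition 7.4.** *The data above extend to a regular bow solution $\mathcal B$, and $\chi$ extends to a section of $E\otimes H$ satisfying (5.3) and $\langle\chi,\chi\rangle_H=1_E/4\pi^2$.*

*Proof.* Lemma 2.2 provides the limiting fibres $V_{\lambda\pm}$ and the residues $\rho_\pm$. We construct the rest in turn.

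*The embeddings.* By Proposition 7.3 and $\mathcal D_A\psi=D_A\chi$, both $\nabla_s\psi$ and $t_j\psi-\psi T_j$ are square integrable in $s$, locally in $C^m$ on $X$. So $\psi_s$ has limits $\psi_{\lambda\pm}$, and these are equivariant. By Fatou's lemma they take values in $L^2$. Strong continuity of $P_s=\psi_s\psi_s^*$ gives $\psi_{\lambda\pm}\psi_{\lambda\pm}^*=1\otimes P_\lambda$.

Thus $V_\lambda$ is finite dimensional, and $\psi_{\lambda\pm}=(1\otimes\psi_\lambda)\iota_\pm^*$ for equivariant isometric embeddings $\iota_\pm$. In particular, $\psi(x)$ takes values in $\mathcal U_x$.

*The fundamental data.* By Lemma 2.2, the $L^2$ solution $\chi$ of $\mathcal D^*\chi=0$ has limits at $\lambda\pm$. Put
$$[\chi^A]=\sum_\pm\pm\operatorname{tr}_{M_\lambda}\big(\chi^A(\lambda\pm)\iota_\pm\big).$$
Take the partial trace of (6.3) and then its jump at $\lambda$. Only the term containing $\partial_sG$ survives, and
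$$[\chi^A](x)\,\psi_\lambda(y)^\dagger=J_\lambda D_A^*.\tag{7.5}$$

Let $W_\lambda$ be the space of harmonic sections spanned by the columns of $J_\lambda$. The adjoint of (7.5) shows that $D_AW_\lambda\subset V_\lambda$. The common kernel of the $D_A$ consists of parallel sections, so $W_\lambda$ is finite dimensional.

Give $W_\lambda$ the inner product for which its inclusion $\chi_W$ satisfies $J_\lambda=\chi_W\chi_W^\dagger$. Define $Q$ by
$$D_A\chi_W=-\psi_\lambda\tilde Q_A.$$
This is the $W$ row of $D_A\chi=\mathcal D_A\psi$. Equation (7.5) becomes $[\chi^A]+\chi_W\tilde Q_A^*=0$, which is exactly the equation $\mathcal D_A^*\chi=0$ at $\lambda$. So (5.3) holds on the whole bow.

*The matching condition.* Differentiating $\mathcal D_A^*\chi=0$ gives $\mathcal D_A^*\mathcal D_C\psi=\delta_{AC}\gamma^*\chi$. By the remark in the proof of Lemma 2.7, $\psi_\lambda(x)$ annihilates the defect in (2.4) for every $x$. So the defect is zero.

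*Regularity.* Suppose $u\in\mathcal U(R_y,\mathcal B)$ and $q(u)=0$. For $x\neq y$, (2.6) gives $\mathcal D^*(\chi(x)u)=0$. So $\chi u=0$, by Lemma 3.1. Then $\mathcal D_A(\psi u)=D_A(\chi u)=0$, so $\psi u=0$ and $u=0$.

*Normalization.* For $x\neq y$, Lemma 2.10 and (7.2) show that $G(x,y)$ takes values in $\mathcal U(R_y,R_x)$. By (7.2) and the definition of $J_\lambda$, it satisfies (6.2). Lemma 3.4 gives $d^2G_s(x,y)\to\langle\chi,\chi\rangle_H(x)$ as $y\to x$. This limit is $1/4\pi^2$. ∎

*Proof of Theorem 1.2.* Parts (1) and (2) are Proposition 5.2 and Corollary 6.4. The condition in (3) is necessary by Lemma 5.4.

Conversely, given $E$, let $\mathcal B$ be the solution of Proposition 7.4. Then $2\pi\chi$ embeds $E^*$ isometrically in $\ker\mathcal D^*$. The embedding is parallel, because $\nabla\chi$ lies in the image of $\mathcal D$. Thus $\mathrm{Up}(\mathcal B)=E\oplus E'$, and by Corollary 6.4 there is a corresponding splitting $\mathcal B=\mathcal B_1\oplus\mathcal B'$.

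The sections $\chi$ and $\psi$ of this section vanish on $\mathcal B'$. But $\psi$ and $\chi_W$ are inclusions. So $\mathcal B'=0$, and $E=\mathrm{Up}(\mathcal B)$.

The last statement follows from Proposition 3.6, since $\mathbf x$ is determined by the eigenvalues of the rotations of $\beta$, and $E$ has finitely many resonant points. ∎

## 8. Isometry

Let $E=\mathrm{Up}(\mathcal B)$. By Lemma 5.4, Section 7 and Corollary 6.4, the maps $\psi_s$ and $\psi_\lambda$ are unitary onto the $L^2$ kernels of $D^*$, and $\chi_\xi=G\gamma_\xi\psi$.

For a $\mathfrak u(E)$-valued one-form $a$, let $a_A$ be the corresponding variation of $D_A$. Define a variation $\mathcal Na$ of the bow data by
$$(\mathcal Na)_{\Xi,C}=-\psi^*a_C\chi_\xi-\sum_A\epsilon_{AC}\,\chi_{\tilde\xi}^*a_A^*\psi,\qquad(\mathcal Na)_{\tilde Q,C}=-\psi_\lambda^*a_C\chi_W.\tag{8.1}$$
Equivalently,
$$\langle Y,\mathcal Na\rangle=-\operatorname{Re}\sum_A\int_X\langle\psi Y_A,a_A\chi\rangle.$$
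So $\mathcal N$ is quaternion linear. It is bounded on $L^2$, since $\psi$ is isometric and $\|\chi\|_H$ is constant.

Consider a curve of bow solutions through $\mathcal B$, with velocity $Y$. Identify the resulting bundles so that $\langle\dot\chi,\chi\rangle_H=0$, and let $a$ be the derivative of the connection. Differentiating (5.3) gives
$$a_A\chi+D_A\dot\chi=\mathcal D_A\dot\psi-\psi Y_A,\qquad D_A^*\dot\psi=-a_A^*\psi.\tag{8.2}$$

**Proposition 8.3.** *We have $a=4\pi^2\mathcal N^*Y$. If $Y$ satisfies (2.11), then $a\in\mathcal H_E$ and $\|a\|=2\pi\|Y\|$.*

*Proof.* Let $Z=\langle\nabla\dot\chi,\chi\rangle_H$. Differentiating $\langle\nabla\chi,\chi\rangle_H=0$ gives $Z-Z^\dagger=-a/4\pi^2$. Pair (8.2) pointwise with $a'_A\chi$, for any $\mathfrak u(E)$-valued one-form $a'$, and sum over $A$. The term $\mathcal D_A\dot\psi$ drops out, and we obtain
$$\langle a,a'\rangle=-4\pi^2\operatorname{Re}\sum_A\langle\psi Y_A,a_A'\chi\rangle.$$
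This is the first assertion. In particular $a\in L^2$.

By (5.1), $\|uY_A\|\leq Cr^{-1/2}q(u)^{1/2}$. Hence $\|\dot\chi\|_H=O(r^{-1/2})$. As $\dot\chi$ lies in the image of $\mathcal D$, its $W$ rows are $O(r^{-1})$. Differentiating $\psi=q^{-1}\gamma^*\chi$ gives $\sup_s|\dot\psi_s|=O(r^{-2})$, which is square integrable on $X$.

So $u=\psi^*\dot\psi$ is defined and skew hermitian. It satisfies (2.5), because as $s\to\lambda\pm$ the map $\psi_s$ converges weakly and $\dot\psi_s$ converges strongly.

Apply $\psi^*$ to the first equation of (8.2). The term $D_A\dot\chi$ integrates to zero. In the rows $\xi$ this follows from the rapid decay of $\psi$, and in the $W$ rows from $\dot\chi_W=O(r^{-1})$. By (5.3),
$$\xi_C^*\psi=\psi\,\Xi_C^*+\sum_A\epsilon_{AC}D_A\chi_{\tilde\xi},\qquad\text{so}\qquad\psi^*\xi_C\dot\psi=\Xi_Cu-\sum_A\epsilon_{AC}\chi_{\tilde\xi}^*a_A^*\psi.$$
The result is
$$(\mathcal Na)_C=Y_C-\mathcal D_Cu.$$
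In particular $u$ is piecewise $H^1$, so $u\in\mathcal U(\mathcal B,\mathcal B)$.

We may change the identification of the bundles by a compactly supported infinitesimal gauge transformation $\zeta$. The same computation then applies to $a+d_\nabla\zeta$, with a different $u$. If $Y$ satisfies (2.11), it follows that
$$\langle a,a+d_\nabla\zeta\rangle=4\pi^2\langle Y,\mathcal N(a+d_\nabla\zeta)\rangle=4\pi^2\|Y\|^2$$
for every $\zeta$. So $d_\nabla^*a=0$ and $\|a\|=2\pi\|Y\|$. Finally $d_\nabla^+a=0$, since $a$ is tangent to a curve of instantons. ∎

**Lemma 8.4.** *If $a\in\mathcal H_E$, then $\mathcal Na$ satisfies (2.11).*

*Proof.* Let $Y$ be the gauge direction of a skew hermitian $u\in\mathcal U(\mathcal B,\mathcal B)$. The corresponding variation of the connection is $4\pi^2\mathcal N^*Y=d_\nabla\zeta$, with $\zeta=\pm4\pi^2\langle\chi u,\chi\rangle_H$. By Lemma 5.4, $\zeta\to0$ at infinity.

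The truncations $(1-\varepsilon/|\zeta|)_+\zeta$ have compact support, and their derivatives converge to $d_\nabla\zeta$ in $L^2$. So $\langle a,d_\nabla\zeta\rangle=0$, and $\mathcal Na$ is orthogonal to the gauge directions. The same holds for the quaternionic multiples of $a$. This is (2.11). ∎

**Proposition 8.5.** *If $a\in\mathcal H_E$ and $\mathcal Na=0$, then $a=0$.*

*Proof.* The Clifford relations and $d_\nabla^*a=d^+_\nabla a=0$ give
$$D_A^*(a_C\chi)+a_A^*D_C\chi=\delta_{AC}(a_1^*D_1\chi+a_2^*D_2\chi).$$
Put $m=a_2^*\psi$ and $\varphi=Gm$. By (5.3), $D_A^*(a_1\chi)=\sum_C\epsilon_{AC}\mathcal D_Cm$. Then (3.2) gives
$$D_A^*(a_1\chi+\kappa\varphi)=\sum_C\epsilon_{AC}\Delta\mathcal D_C\varphi.$$
By (8.1), $\psi^*(a_1\chi+\kappa\varphi)=-(\mathcal Na)_1=0$ in every row. Using $1=P+DGD^*$, we obtain
$$a_1\chi=D_1\mathcal D_2\varphi-\mathcal D_1D_2\varphi=\mathcal D_2D_1\varphi-D_2\mathcal D_1\varphi.\tag{8.6}$$
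Apply $\mathcal D_2^*$ to the first expression and $\mathcal D_1^*$ to the second. This gives $D_1q\varphi=D_2q\varphi=0$ away from $\Lambda$. There $E\otimes R_s$ has no parallel sections, so $q\varphi=0$.

The sections $m_s$ are bounded in $L^1(X)$ and converge locally as $s\to\lambda\pm$. The Green's kernels tend to zero uniformly at infinity. So $\varphi(x)$ is continuous on each closed subinterval and satisfies (2.5). By Lemma 2.10 it takes values in $\mathcal U_x$, and $q\varphi=\sum_\lambda c_\lambda\delta_\lambda$ is a sum of point masses.

The section $\varphi$ is determined by the values $\varphi_\lambda$, so it is smooth in $x$. We may therefore repeat the preceding step on the whole bow. It shows that each $c_\lambda$ maps $V_\lambda$ to parallel sections of $E\otimes R_\lambda$.

Let $w$ be such a parallel section. The bundle $R_\lambda^*$ is the Up transform of the solution with $V=0$ and $W_\lambda=\mathbb C$. By Corollary 6.4 it is irreducible, and a nonzero $w$ exhibits that solution as a summand of $\mathcal B$. So $w\in\chi_W(W_\lambda)$.

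Now $a_2w$ is an $L^2$ solution of $D^*(a_2w)=0$, and $\psi_\lambda^*a_2w=0$ because $\mathcal Na=0$. Hence $a_2w=0$. It follows that $m_\lambda$, and therefore $\varphi_\lambda$, is pointwise orthogonal to $w$. Thus
$$q(\varphi)=\sum_\lambda\langle c_\lambda,\varphi_\lambda\rangle=0.$$
So $\varphi=0$, and (8.6) gives $a_1=0$. Since $a$ is skew hermitian, $a=0$. ∎

*Proof of Theorem 1.3.* Regularity is an open condition, by (5.1) and the properness of $r$. A gauge transformation fixing a regular solution induces a parallel automorphism of $E$. By Lemma 5.4 this automorphism tends to the identity at infinity, so it is the identity. By Corollary 6.4 the gauge transformation is trivial. Thus the action is free, and $\mathcal M$ is a hyperkähler manifold.

The description of $\mathcal M/K$ follows from Theorem 1.2. By Proposition 8.3, the differential $4\pi^2\mathcal N^*$ maps $T_{\mathcal B}\mathcal M$ into $\mathcal H_E$, is quaternion linear, and multiplies norms by $2\pi$. If $a\in\mathcal H_E$ is orthogonal to its image, then $\mathcal Na=0$ by Lemma 8.4. Hence $a=0$ by Proposition 8.5. ∎
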